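# Noisy matrix completion at the optimal sampling rate, with no condition number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a $\mu$-incoherent $n\times n$ matrix of rank $r$ can be estimated in polynomial time at the minimax rate $\sigma\sqrt{nr/p}$ from $O(\mu rn\log n)$ noisy entries. Here $\sigma$ is the noise level and $p$ is the sampling probability. The error and the sample size are both optimal up to constants, and nothing is assumed about the nonzero singular values. Ordinary nuclear-norm penalized least squares attains the same bounds once the smallest nonzero singular value exceeds $C\sigma\sqrt{n\log n/p}$. This settles the question of the optimal sample size for that estimator, left open by Chen, Chi, Fan, Ma and Yan. The proof carries the deflation and polynomial-expansion method of Zhou and Chen from a missing diagonal to a random mask.

## 1. Problem and results

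Fix $M=U\Sigma V^\top\in\mathbb R^{n_1\times n_2}$ of rank $r\ge1$. Put $n=n_1+n_2$, $\kappa=\sigma_1(M)/\sigma_r(M)$, and
$$\nu=\max\{\|U\|_{2,\infty}^2,\|V\|_{2,\infty}^2\}=:\frac{\mu r}{\min(n_1,n_2)}.$$
The norms $\|\cdot\|$, $\|\cdot\|_{2,\infty}$ and $\|\cdot\|_\infty$ are the spectral norm, the largest row norm and the largest absolute entry.

We observe $Y=M+\sigma E$ on a set $\Omega$ whose indicators $\delta_{ij}$ are independent Bernoulli$(p)$ variables. The $E_{ij}$ are independent, centered and independent of $\Omega$. They satisfy
$$\mathbb E|E_{ij}|^k\le \mathfrak m_k:=\mathbb E|\mathcal N(0,1)|^k\qquad(k=2,3,\dots).$$
Up to a constant factor in $\sigma$, this covers all sub-Gaussian noise, including heteroskedastic noise.

### 1.1 Previous work

Take $n_1=n_2$ for this discussion. Order $\mu rn\log n$ samples are necessary even without noise [3, 10]. Frobenius error of order $\sigma\sqrt{nr/p}$ is unavoidable (see [2] and Section 6). The problem is to attain both limits at once.

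**With noise.**

- Candès and Plan [2] proved stability of nuclear-norm minimization. Their error bound is of order $\sigma n^{3/2}$ in this model.
- Koltchinskii, Lounici and Tsybakov [14] and Negahban and Wainwright [17] obtained errors of order $\max(\sigma,\|M\|_\infty)\sqrt{nr\log n/p}$. These do not vanish with the noise.
- Keshavan, Montanari and Oh [13] obtained $\kappa^2\sigma\sqrt{nr/p}$ for strong signals. Their sample size is quadratic in $r$ and polynomial in $\kappa$.
- Chen, Chi, Fan, Ma and Yan [5, Theorem 2] analyzed nuclear-norm penalized least squares under the conditions
$$n^2p\gtrsim\kappa^4\mu^2r^2n\log^3n,\qquad \sigma_r(M)\gtrsim\kappa^2\sqrt{\mu r}\,\sigma\sqrt{n\log n/p}.$$
Their Frobenius error is $\kappa\,(\|M\|_F/\sigma_r(M))\,\sigma\sqrt{n/p}$. They left the suboptimal dependence on $r$ and $\kappa$ open.

**Without noise.** Following Chen [4] and Ding and Chen [7], Hariri [10] and Yan et al. [20] recently proved exact recovery by nuclear-norm minimization from $O(\mu rn\log n)$ samples. For low-rank iterative methods, Cai, Lu and You [8] need $O(\mu rn\log n\log(2\mu r\kappa))$ samples and use sample splitting. Earlier stagewise methods [9, 11] need higher powers of $r$.

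### 1.2 New results

Fix $\gamma\ge1$, and let $C_0$ be a sufficiently large constant depending only on $\gamma$. The letter $C$ denotes absolute constants. Throughout we assume
$$p\ge C_0\,\nu\log n. \tag{1}$$
The threshold corresponds to $C_0\mu r\max(n_1,n_2)\log n$ expected samples. Define
$$\lambda_*=C_0\sigma\sqrt{n/p},\qquad \tau_*=\lambda_*\sqrt{\log n},\qquad \mathcal G(X)=X+p^{-1}P_\Omega(Y-X),$$
where $P_\Omega$ zeroes the unobserved entries. As in [4, 8], we track several norms together:
$$\|B\|_\nu=\max\big\{\|B\|,\ \nu^{-1/2}\|B\|_{2,\infty},\ \nu^{-1/2}\|B^\top\|_{2,\infty},\ \nu^{-1}\|B\|_\infty\big\}.$$

Odd functions act on matrices through their singular values, and $S_\lambda$ denotes soft thresholding at level $\lambda$. Let $\chi$ be the distribution function of the density proportional to $\exp(-(x-1)^{-2}-(2-x)^{-2})$ on $(1,2)$. Set
$$f_\circ(x)=\int_0^x\chi(|y|)\,dy,\qquad \varphi(y)=\int_0^y\big(f_\circ^{-1}(u)-u\big)\,du\quad(y\ge0),$$
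where the inverse takes values in $[1,\infty)$. The last integrand is nondecreasing, from $1$ to $3/2$. So $\varphi$ is convex and $y\le\varphi(y)\le 3y/2$.

**Theorem 1 (minimax rate for every spectrum).** Let $\sigma>0$. With probability at least $1-n^{-\gamma}$, the convex program
$$\min_X\ \frac1{2p}\|P_\Omega(Y-X)\|_F^2+\tau_*^2\sum_i\varphi\big(\sigma_i(X)/\tau_*\big) \tag{2}$$
has a unique solution $\widehat X$, and $\|\widehat X-M\|_\nu\le C\tau_*$. On the same event, $\widehat M=S_{\lambda_*}(\mathcal G(\widehat X))$ has rank at most $r$ and satisfies
$$\|\widehat M-M\|\le \tfrac32C_0\,\sigma\sqrt{n/p},\qquad \|\widehat M-M\|_F\le3C_0\,\sigma\sqrt{nr/p}.$$

**Theorem 2 (the nuclear norm).** Fix $\lambda>0$ with $\lambda\ge\lambda_*$, and put $\tau=\max(\lambda,\tau_*)$. Suppose $M$ has no singular value in $(\lambda/4,3\tau)$, which holds in particular if $\sigma_r(M)\ge3\tau$. With probability at least $1-n^{-\gamma}$, the program
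$$\min_X\ \frac1{2p}\|P_\Omega(Y-X)\|_F^2+\lambda\|X\|_* \tag{3}$$
has a unique solution $\widehat M_\lambda$. It has rank at most $r$, and
$$\|\widehat M_\lambda-M\|\le\tfrac32\lambda,\qquad\|\widehat M_\lambda-M\|_F\le3\lambda\sqrt r,\qquad\|\widehat M_\lambda-M\|_\nu\le C\tau .$$

Taking $\lambda=\lambda_*$ improves the sample size of [5] by the factor $\kappa^4\mu r\log^2n$ and its signal requirement by the factor $\kappa^2\sqrt{\mu r}$. It also removes $\kappa$ from all the error bounds.

**Theorem 3 (a deflation algorithm).** Fix $\tau_0>\max(\|M\|,\tau_*)$. Starting from $X_{-1}=0$, set
$$\tau_t=\max(2^{-t}\tau_0,\tau_*),\qquad X_t=\tau_t\,f_\circ\big(\mathcal G(X_{t-1})/\tau_t\big).$$
With probability at least $1-n^{-\gamma}$, for all $0\le t\le n^\gamma$,
$$\operatorname{rank}X_t\le r,\qquad\|X_t-M\|_\nu\le C\tau_t,\qquad\|\mathcal G(X_{t-1})-M\|\le\frac{\tau_t}{2\sqrt{\log n}}.$$

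Each step is a rank-$r$ truncated SVD of a sparse-plus-low-rank matrix, and all steps use the same sample. If $\sigma=0$, the error decays geometrically at the optimal sample size, which removes the factor $\log(2\mu r\kappa)$ from [8]. If $\sigma>0$, then $S_{\lambda_*}(\mathcal G(X_{t-1}))$ obeys the bounds for $\widehat M$ in Theorem 1 as soon as $\tau_t=\tau_*$.

**Scope.** The estimators use $p$ and the noise bound $\sigma$, but not $r$, $\mu$ or $\kappa$. We do not claim that the entrywise bounds are optimal. We do not analyze (3) when $M$ has singular values in the excluded window; Theorems 1 and 3 cover those matrices.

### 1.3 Method

Zhou and Chen [21] removed the condition number from heteroskedastic PCA, where the diagonal of a Gram matrix must be imputed. They descend through the spectrum, so that the imputation error at each stage is proportional to the current scale and not to $\|M\|$. Following Xia [19], they expand the spectral estimator into polynomials of the perturbation and bound each polynomial row by row.

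We follow the same plan for a random mask. The new difficulty is that the imputation error is fed back through the same mask. The polynomials are therefore nested combinations of matrix products and entrywise products. Section 3 bounds all of them, and its spectral-norm bound loses no logarithm. That sharpness lets us replace spectral gaps by a smooth cutoff in Section 4. Section 5 shows that the true iteration follows the expansion.

The comparison with a matrix of logarithmic dimension is adapted from Bandeira and van Handel [1]. Taking the moment order inversely proportional to the degree is due to Candès and Tao [3]. Lemma 5 is related to the graph bounds of Mingo and Speicher [16] and to Hariri's bound for cycles of frame vectors [10]. The debiasing map $\mathcal G$ appears in [6].

## 2. Reduction to a fixed point

Call an odd $C^\infty$ function $f$ a *cutoff* if $f=0$ on $[-1,1]$, $f'=1$ on $[2,\infty)$, and
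$$\sup|f^{(j)}|\le\Gamma^j j^{3j/2}\qquad(j\ge1).$$
Here $\Gamma$ is an absolute constant. We choose it so that $f_\circ$ and all the functions
$$f_\theta(x)=(x-\theta\operatorname{sgn}x)\chi(|x|),\qquad0\le\theta\le1,$$
are cutoffs. This is possible because Cauchy's estimate on the disc $|z-x|\le x/4$ bounds the $j$th derivative of $e^{-1/x^2}$ at $x>0$ by $j!(4/x)^je^{-1/(2x^2)}\le4^jj^{3j/2}$. The Leibniz rule then gives the claim.

**Theorem 4.** Fix a cutoff $f$ and $\tau>0$ with $\tau\ge\tau_*$. With probability at least $1-n^{-\gamma}$, the map $X\mapsto\tau f(\mathcal G(X)/\tau)$ has an isolated fixed point $X$ such that
$$\operatorname{rank}X\le r,\qquad \|X-M\|_\nu\le C\tau,\qquad\|\mathcal G(X)-M\|\le\frac{\tau}{2\sqrt{\log n}}.$$

*Proof of Theorems 1 and 2 from Theorem 4.* For a convex penalty $\mathcal R$, a matrix $X$ minimizes the penalized loss exactly when $\mathcal G(X)-X\in\partial\mathcal R(X)$, that is, when $X=\operatorname{prox}_{\mathcal R}(\mathcal G(X))$. The set of minimizers is convex, so an isolated minimizer is unique.

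The proximal map of a sum of an even convex function over the singular values applies the scalar proximal map to each singular value [15]. It is therefore $\tau_*f_\circ(\cdot/\tau_*)$ for (2) and $S_\lambda$ for (3).

We also use a consequence of Weyl's inequality. If $\|G-M\|\le\lambda/2$, then $S_\lambda(G)$ has rank at most $r$, and
$$\|S_\lambda(G)-M\|\le\tfrac32\lambda,\qquad \|S_\lambda(G)-M\|_F\le\tfrac32\lambda\sqrt{2r}. \tag{4}$$
Theorem 1 follows by taking $f=f_\circ$ and $\tau=\tau_*$.

For Theorem 2, take $f=f_{\lambda/\tau}$. The fixed point satisfies $\|\mathcal G(X)-M\|\le\lambda/2$. Hence every singular value of $\mathcal G(X)$ is at most $3\lambda/4$ or at least $5\tau/2$. The maps $\tau f(\cdot/\tau)$ and $S_\lambda$ therefore agree in a neighborhood of $\mathcal G(X)$. So $X$ is an isolated minimizer of (3), and (4) applies. ∎

**Conventions.** Replace each $n_1\times n_2$ matrix $X$ by its symmetric dilation $\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$. This preserves $\|\cdot\|$ and $\|\cdot\|_\nu$, and odd functions now act by the usual functional calculus.

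Let $\xi$ and $N$ be the dilations of $(\delta_{ij}/p-1)$ and $(\delta_{ij}E_{ij}/p)$. Write $HX=\xi\circ X$ for the entrywise product. Then
$$\mathcal G(X)=M+H(M-X)+\sigma N.$$
Norms of linear maps on matrices are those induced by the Frobenius norm.

Let $\mathcal B$ be the unit ball of $\|\cdot\|_\nu$ in $\mathbb C^{n\times n}$. Let $P$ be the orthogonal projection onto the range of the dilated $M$. Its rows have norm at most $\sqrt\nu$, so $PBP\in\mathcal B$ whenever $\|B\|\le1$.

Put
$$K=\lceil10\gamma\log n\rceil,\qquad \ell=16K.$$
Let $\epsilon>0$ be a sufficiently small absolute constant. The constants $C$ and $C_1$ below do not depend on it. Choose $C_0$ so large that
$$\nu\ell\le\epsilon^2p,\qquad \sigma\sqrt{n\ell/p}\le\epsilon\tau_*. \tag{5}$$
Since $\nu\ge1/n$, it follows that $1/n\le\nu\ell\le1$, $\ell\le\epsilon^2n$, and $\|H\|\le1/p\le\epsilon^2n$.

## 3. Nested polynomials in the mask and the noise

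### 3.1 A deterministic bound

**Lemma 5.** Let a multigraph, with loops allowed, have $v$ vertices, $s$ edges, $c$ components, and all degrees even. Orient each edge $e=(x,y)$ and give it a matrix $B^e\in\mathcal B$. For any sets $I_x\subseteq[n]$,
$$\Big|\sum_{(i_x)\in\prod_x I_x}\ \prod_{e=(x,y)}B^e_{i_xi_y}\Big|\le n^c\nu^{s-v+c}.$$

*Proof.* The sum factors over components, so assume $c=1$. Every cut then has positive even size. We induct on $v$.

Suppose a vertex set $S$ induces a subgraph with $s_S$ edges that contains two edge-disjoint spanning trees. Then for $a,b\in S$ and vectors $y,z$,
$$\sum_{i\in[n]^S}|y_{i_a}||z_{i_b}|\prod_{e=(x,x')\text{ in }S}|B^e_{i_xi_{x'}}|\le\|y\|_2\|z\|_2\,\nu^{s_S-|S|+1}. \tag{6}$$
To see this, bound each of the $s_S-2(|S|-1)$ edges outside the trees by $\nu$. Apply Cauchy–Schwarz, grouping $y$ with one tree and $z$ with the other. Summing from the leaves toward $a$ and $b$ bounds the two sums of squares by $\|y\|_2^2\nu^{|S|-1}$ and $\|z\|_2^2\nu^{|S|-1}$.

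By the Nash-Williams–Tutte theorem [18], two such trees exist if every partition of $S$ into $m$ parts has at least $2(m-1)$ crossing edges.

If the graph has no cut of size two, each partition into $m\ge2$ parts has at least $2m$ crossing edges. Then (6) for the whole graph, with $y=z=\mathbf 1$, proves the lemma. This includes the case $v=1$.

Otherwise, choose an inclusion-minimal set $S$ with exactly two boundary edges. Each nonempty proper subset of $S$ has at least four boundary edges. A partition of $S$ into $m\ge2$ parts therefore has at least $(4m-2)/2$ crossing edges, so (6) applies.

Let $a,b\in S$ be the inner endpoints of the two boundary edges. Summing over the labels in $S$, with $i_a$ and $i_b$ fixed, defines a matrix $T$, which is diagonal if $a=b$. By (6), $\|T\|\le\nu^{s_S-|S|+1}$.

For $B,B'\in\mathcal B$ we have $\|BTB'\|_\nu\le\|T\|$. We may thus replace $S$ and its boundary edges by a single edge carrying an element of $\mathcal B$, at the cost of a factor $\nu^{s_S-|S|+1}$. The new graph is connected, has even degrees, and has $v-|S|$ vertices and $s-s_S-1$ edges. The induction hypothesis completes the proof. ∎

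### 3.2 Comparison with dimension $\ell$

Put $\Xi=\sqrt{p/\nu}\,\xi$ and $\Theta=\sqrt{p/\nu}\,N$. A *diagram* is a multigraph with oriented solid and dashed edges, labeled as follows.

- Each dashed edge carries $\Xi$ or $\Theta$.
- Each $\Theta$-edge has its own parallel solid *companion*, which carries the constant matrix $\sqrt{\nu/n}\,\mathbf 1\mathbf 1^\top$.
- Every other solid edge carries a deterministic element of $\mathcal B$.

The *value* of a diagram is the sum, over all labelings of its vertices by $[n]$, of the product of the corresponding matrix entries.

Let $Z$ be a symmetric $\ell\times\ell$ matrix whose entries on and above the diagonal are independent copies of $|G|R$. Here $G$ is standard normal, and $R$ is independent of $G$ and equals $2$ or $-1/2$ with probabilities $1/5$ and $4/5$. Then
$$\mathbb EZ_{ab}=0,\qquad \mathbb EZ_{ab}^m\ge\mathfrak m_m\quad(m\ge2).$$
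Put $\zeta=\|Z\|/\sqrt\ell$. The standard sub-Gaussian bound $\mathbb P\{\|Z\|>C(\sqrt\ell+t)\}\le4e^{-t^2}$ [12, §4.4] gives
$$\mathbb E\zeta^d\le C^d\qquad(d\le\ell). \tag{7}$$

The *shadow* of a diagram, marked by $\flat$, uses labels in $[\ell]$. It has $\mathbf 1\mathbf 1^\top/\ell$ on every solid edge and $\sqrt\ell\,Z$ on every dashed edge.

**Lemma 6.** Let a diagram have $v\le\ell$ vertices, $s$ solid edges and $d$ dashed edges. Regard the solid and dashed graphs as graphs on all $v$ vertices. Suppose the solid graph has even degrees and $c$ components. Let $\beta$ be the cycle rank of the dashed graph (edges minus vertices plus components). Then
$$|\mathbb E\operatorname{val}|\le C^{v+d}\,n^{c+\beta}\,(\nu\ell)^{s-v}\,\mathbb E\operatorname{val}^\flat .$$

*Proof.* Group the labelings by the partition $\pi$ of the vertices into classes with equal labels. Suppose $\pi$ has $u$ classes. In the quotient graph the dashed edges form $b$ bundles of parallel edges, of sizes $m_1,\dots,m_b$. Distinct classes receive distinct labels, so distinct bundles are independent. The contribution of $\pi$ vanishes if there is a dashed loop, a bundle of size one, or a bundle with exactly one $\Theta$-edge. Assume that none of these occurs.

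*Averaging a bundle.* The entries of $\Xi$ and $\Theta$ in the off-diagonal blocks are $(\delta_{ij}-p)/\sqrt{p\nu}$ and $\delta_{ij}E_{ij}/\sqrt{p\nu}$. Since $p\ge\nu\ell$, the expectation of a bundle of size $m$ is at most
$$p\,(p\nu)^{-m/2}\mathfrak m_m\le\nu^{1-m}\ell^{1-m/2}\mathfrak m_m$$
in absolute value. Write that expectation as the right-hand side times $h_{ij}$, where $i,j$ are the endpoint labels and $|h_{ij}|\le1$.

*Removing the weights $h$.* Split the sum according to which side of the dilation each label lies on. There are at most $2^v$ choices. For a bundle with no $\Theta$-edge, $h$ is now constant.

Now consider a bundle with $j\ge2$ edges of type $\Theta$. A random choice gives a sign matrix $R$ with $\|R\|\le C\sqrt n$ and $\|R\circ h\|\le C\sqrt n$ [12, §4.4]. Iterating the identity $h=R\circ(R\circ h)$ yields
$$h=h_1\circ\dots\circ h_j,\qquad\|h_i\|_\infty\le1,\quad\|h_i\|\le C\sqrt n.$$
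Absorb one $h_i$ into each of the $j$ companions. Since $1/n\le\nu\le1$, we have $\|\sqrt{\nu/n}\,h_i\|_\nu\le C$.

*Summing over labels.* Up to a factor $C^d$, what remains is a sum as in Lemma 5, restricted to injective labelings of the $u$ classes. Möbius inversion on the partition lattice expresses it through unrestricted sums over further quotients. These quotients have even degrees and at most $c$ components.

The absolute Möbius coefficients, weighted by $x^{u-\#\text{blocks}}$, sum to $\prod_{i<u}(1+ix)$. Since $u\nu\le1$, Lemma 5 bounds the injective sum by
$$n^c\nu^{s-u}\prod_{i<u}(1+i\nu)\le2^vn^c\nu^{s-u}.$$
Hence the contribution of $\pi$ is at most
$$C^{v+d}n^c\,\nu^{s-u+b-d}\ell^{b-d/2}\prod_i\mathfrak m_{m_i}
=C^{v+d}n^c(\nu\ell)^{s-v}(\nu\ell)^{v-u-d+b}\,\ell^{u-s+d/2}\prod_i\mathfrak m_{m_i}.$$
The dashed graph has $\beta-d+v$ components, and its quotient has no more. Thus $u\le b+\beta-d+v$, and so $(\nu\ell)^{v-u-d+b}\le(\nu\ell)^{-\beta}\le n^\beta$.

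*Comparison.* Every partition contributes a nonnegative amount to $\mathbb E\operatorname{val}^\flat$. Since $\ell(\ell-1)\cdots(\ell-u+1)\ge(\ell/e)^u$, our partition $\pi$ contributes at least $e^{-v}\ell^{u-s+d/2}\prod_i\mathfrak m_{m_i}$. Summing over $\pi$ proves the lemma. ∎

### 3.3 Links and words

Define two classes of random matrices recursively.

- A **link** is either $\sqrt{p/n}\,N$, or $\Xi\circ A$ for a word $A$.
- A **word** is a product $\ell^{-h/2}A_1\cdots A_m$. Each factor is a link or a deterministic element of $\mathcal B$. At least one factor is deterministic, and no two deterministic factors are adjacent. The exponent $h\in\{0,1,2\}$ counts the end factors that are links.

The *degree* is the total number of occurrences of $\Xi$ and $N$. Both classes are closed under transposition.

A *mixture* of links, or of words, of a given degree is an integral of them against a deterministic complex measure. Its *mass* is the total variation of that measure.

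**Proposition 7.** Let $1\le k\le K$. Each of the following bounds fails with probability at most $e^{-2K}$.

1. If $L$ is a mixture of links of degree $k$ and mass at most $a$, then $\|L\|\le C^ka$.
2. If $A$ is a mixture of words of degree $k$ and mass at most $a$, then $\|A\|_\nu\le C^ka$.
3. Let $A,A'$ be mixtures of words with masses at most $a,a'$ and degrees summing to $k-1$. Then both of the maps
$$\mathcal T_1X=\ell^{-1/2}A\,(\Xi\circ(A'X)),\qquad \mathcal T_2X=\ell^{-1/2}A\,(\Xi\circ(XA'))$$
have norm at most $C^kaa'$.

*Proof.* Put $q=2\lceil K/k\rceil$ and $d=qk$, so that $2K\le d\le4K$. It suffices to bound the $L^q$ norm of each quantity by $C^k$ for single links and words. Minkowski's inequality then handles mixtures. Markov's inequality, at $e^k$ times the $L^q$ bound, gives failure probability at most $e^{-d}$.

*Diagrams.* An entry of a link or word is a scalar times the value of a diagram with two terminals whose labels are fixed. Matrix multiplication joins diagrams in series. Entrywise multiplication by $\Xi$ adds a dashed edge between the terminals. The link $\sqrt{p/n}\,N$ is a $\Theta$-edge with its companion.

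Induction gives two facts about a link or word of degree $j$.

- The solid edges form a path between the terminals that passes through every vertex. Its length is at most $2j-1$ for a link and $2j+1$ for a word.
- The dashed edges form a forest. For a word, the two terminals lie in different trees, because a deterministic factor separates them.

*Shadows.* We keep the scalar prefactors when forming shadows. We claim that links and words of degree $j$ satisfy
$$\|L^\flat\|\le\zeta^j,\qquad \operatorname{rank}A^\flat\le1,\qquad\|A^\flat\|_\infty\le\zeta^j/\ell. \tag{8}$$
The shadow of the noise link is $Z/\sqrt\ell$. If $A^\flat=xy^\top$, then
$$\|\sqrt\ell\,Z\circ A^\flat\|=\sqrt\ell\,\|\operatorname{diag}(x)Z\operatorname{diag}(y)\|\le\zeta\ell\|A^\flat\|_\infty .$$
The shadow of a word contains the rank-one factor $\mathbf 1\mathbf 1^\top/\ell$. Each end of the word contributes $\ell^{-1/2}$ to the bound on an entry, either through the prefactor or through a row or column norm of $\mathbf 1\mathbf 1^\top/\ell$. This proves (8) by induction.

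If $A'^\flat=xy^\top$, then also
$$\|Z\circ(A'^\flat X)\|_F\le\|x\|_\infty\|Z\|\,\|X^\top y\|_2\le\zeta\ell\|A'^\flat\|_\infty\|X\|_F .$$
The same bound holds for $Z\circ(XA'^\flat)$. Hence $\|\mathcal T_i^\flat\|\le\zeta^k$ for $i=1,2$.

*Moments.* Each expression in the table is a scalar multiple of the value of a diagram. The diagram has $d$ dashed edges, even solid degrees, and $v\le q(2k+1)+1\le4d\le\ell$ vertices.

| Expression | $s-v$ | $c$ | $\beta$ | Bound on its shadow |
|---|---|---|---|---|
| $\operatorname{tr}(LL^*)^{q/2}$ or $\operatorname{tr}(AA^*)^{q/2}$ | $0$ | $1$ | $\le1$ | $\ell\zeta^d$ |
| $\sum_a((AA^*)_{aa})^{q/2}$ | $q/2-1$ | $1$ | $0$ | $\ell^{1-q/2}\zeta^d$ |
| $\sum_{a,b}\lvert A_{ab}\rvert^q$ | $q-2$ | $1$ | $0$ | $\ell^{2-q}\zeta^d$ |
| $\operatorname{tr}(\mathcal T_1\mathcal T_1^*)^{q/2}$ | $-1$ | $2$ | $0$ | $\ell^2\zeta^d$ |
| $\operatorname{tr}(\mathcal T_2\mathcal T_2^*)^{q/2}$ | $0$ | $2$ | $1$ | $\ell^2\zeta^d$ |

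In the first three rows the solid graph is, respectively, one cycle, $q/2$ cycles sharing a vertex, and $q$ paths sharing their endpoints. Gluing words at their terminals creates no dashed cycle, and it leaves distinct junctions in distinct dashed trees. Gluing links around a cycle creates one dashed cycle.

For the last two rows, the kernels are
$$\sqrt\ell\,(\mathcal T_1)_{ab,a'b'}=\mathbf 1_{b=b'}\sum_iA_{ai}\Xi_{ib}A'_{ia'},\qquad \sqrt\ell\,(\mathcal T_2)_{ab,a'b'}=A_{aa'}\Xi_{a'b}A'_{b'b}.$$
For $\mathcal T_1$, the solid graph is one cycle together with the isolated vertex $b$. The displayed $\Xi$-edges form a star from $b$ to distinct junctions. For $\mathcal T_2$, there are two solid cycles, and the displayed $\Xi$-edges form a single cycle through distinct junctions. This verifies the table.

Apply Lemma 6 and (7), and use $\ell\le n$ and $\nu^{-1}\le n$. The five expectations are at most $n^5C^d$ times $1$, $\nu^{q/2}$, $\nu^q$, $1$ and $1$, respectively. Column norms are handled by transposition. Finally, $n^5\le e^d$, so taking $q$th roots gives the required bounds. ∎

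## 4. Expanding the iteration

### 4.1 One thresholding step

Fix a cutoff $f$ and put $g(x)=x-f(x)$. For $\tau>0$ and real symmetric $W$, define
$$\Phi(W)=M/\tau-f(M/\tau+W)=g(M/\tau+W)-W.$$
The next lemma plays the role that Xia's formula plays in [21]. It requires no spectral gap, and its constants do not depend on $M/\tau$.

**Lemma 8.** There is an absolute constant $C_1\ge1$ such that $\|g(M/\tau)\|_\nu\le C_1$ and, for every $m\ge1$,
$$\Big\|\Phi(W)-g(M/\tau)-\sum_{j=1}^mT_j(W,\dots,W)\Big\|\le\big(C_1\sqrt{m+1}\,\|W\|\big)^{m+1}.$$
Here $T_j(W_1,\dots,W_j)$ is an integral of products
$$B_0W_1B_1\cdots W_jB_j,\qquad B_i\in\mathcal B\cup\{I\},\quad\text{not all equal to }I,$$
against a deterministic measure of mass at most $(C_1\sqrt j)^j$.

*Proof.* Write $M'=M/\tau$. The function $g$ is bounded and $g(M')=Pg(M')P$, which gives the first claim.

Since $g'$ is smooth and supported in $[-2,2]$, we can write $g'(x)=\int e^{itx}\phi(t)\,dt$. Integration by parts gives
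$$|t|^{j-1}(1+t^2)|\phi(t)|\le\sup|g^{(j)}|+\sup|g^{(j+2)}|.$$
Consequently
$$\frac1{j!}\int|t|^{j-1}|\phi(t)|\,dt\le(C\sqrt j)^j. \tag{9}$$

We have $g(x)=\int(e^{itx}-1)(it)^{-1}\phi(t)\,dt$. Iterate Duhamel's formula for $e^{it(M'+W)}$. The term of order $j$ in $g(M'+W)$ is
$$\int(it)^{j-1}\phi(t)\int_{\substack{u_0+\dots+u_j=1\\u_i\ge0}}e^{itu_0M'}We^{itu_1M'}\cdots We^{itu_jM'}\,du\,dt,$$
where the simplex has volume $1/j!$. The remainder after order $m$ has the same form with $j=m+1$ and one $M'$ replaced by $M'+W$. All the exponentials are unitary, so (9) bounds the remainder.

Now write $e^{iuM'}=I+2B_u$. Then $B_u=PB_uP$ and $\|B_u\|\le1$, so $B_u\in\mathcal B$. Expanding every exponential in this way multiplies the mass by at most $3^{j+1}$.

The term containing only identities is $g^{(j)}(0)W^j/j!$. It equals $W$ for $j=1$ and vanishes for $j\ge2$. It therefore cancels the $-W$ in $\Phi$. The remaining terms define $T_j$. ∎

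### 4.2 An approximate trajectory

Let $(\tau_t)_{t\in\mathbb Z}$ be deterministic positive thresholds with $\tau_t\ge\tau_*$ and $\rho_t:=\tau_{t-1}/\tau_t\in[1,2]$. Let $\Phi_t$ and $T_{t,j}$ be the objects of Lemma 8 for $\tau=\tau_t$. In the variables $W_t=(\mathcal G(X_{t-1})-M)/\tau_t$, the thresholding iteration reads
$$M-X_t=\tau_t\Phi_t(W_t),\qquad W_{t+1}=\Psi_t(W_t):=\rho_{t+1}H\Phi_t(W_t)+\sigma N/\tau_{t+1}. \tag{10}$$

We solve (10) degree by degree. Set $D_t^{(0)}=g(M/\tau_t)$, and for $1\le k\le K$ define
$$W_t^{(k)}=\rho_tHD_{t-1}^{(k-1)}+\mathbf 1_{k=1}\,\sigma N/\tau_t,$$
$$D_t^{(k)}=\sum_{j\ge1}\ \sum_{\substack{k_1+\dots+k_j=k\\k_i\ge1}}T_{t,j}\big(W_t^{(k_1)},\dots,W_t^{(k_j)}\big).$$
Thus $D_t^{(k)}$ is the $k$th Taylor coefficient at $0$ of $u\mapsto\Phi_t(\sum_{i\le k}u^iW_t^{(i)})$. In particular, all these matrices are real and symmetric.

**Lemma 9.** For $1\le k\le K$, the matrix $\sqrt\ell\,W_t^{(k)}$ is a mixture of links and $D_t^{(k)}$ is a mixture of words. Both have degree $k$ and mass at most $(C\epsilon)^k$.

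*Proof.* We construct the representations by induction on $k$. Let $w_k$ and $a_k$ be the suprema over $t$ of the two masses, so that $a_0\le C_1$. By (5),
$$w_k\le\epsilon(2a_{k-1}+\mathbf 1_{k=1}).$$

A product from Lemma 8, evaluated at $j$ links, equals $\ell^{h/2}$ times a word, where $h\le\min(j,2)$. For $j\le\ell$,
$$(C_1\sqrt j)^j\,\ell^{-j/2}\,\ell^{\min(j,2)/2}\le C_1^j\,j\le(2C_1)^j.$$
Hence
$$a_k\le\sum_j(2C_1)^j\sum_{k_1+\dots+k_j=k}w_{k_1}\cdots w_{k_j}.$$

Define $x$ by $x\epsilon(2C_1+3)=1/(4C_1)$. Suppose $\sum_{1\le k<m}a_kx^k\le1$. The first recursion gives $\sum_{k\le m}w_kx^k\le1/(4C_1)$. The second then gives $\sum_{1\le k\le m}a_kx^k\le\sum_{j\ge1}2^{-j}=1$. By induction on $m$, both $a_k$ and $w_k$ are at most $x^{-k}$. ∎

For a finite, possibly empty, sequence $\mathbf k=(k_1,\dots,k_j)$ with entries in $[K]$, put
$$|\mathbf k|=\sum_ik_i,\qquad F_{t,\mathbf k}=W_t^{(k_1)}\cdots W_t^{(k_j)}P.$$
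This is a mixture of words of degree $|\mathbf k|$ and mass at most $(C\epsilon)^{|\mathbf k|}$.

Set $\eta=C\epsilon$ with $C$ sufficiently large. Let $\mathcal E_t$ be the event on which both of the following hold.

**(E1)** For $1\le k\le K$, we have $\|W_t^{(k)}\|\le\eta^k/\sqrt\ell$ and $\|D_t^{(k)}\|_\nu\le\eta^k$.

**(E2)** Whenever $m=|\mathbf k|+|\mathbf k'|<K$, the maps
$$X\mapsto F_{t+1,\mathbf k'}^\top\,H(F_{t,\mathbf k}X),\qquad X\mapsto F_{t+1,\mathbf k'}^\top\,H(XF_{t,\mathbf k}^\top)$$
have norm at most $\eta^{m+1}$.

There are at most $(m+1)2^m\le4^m$ pairs $(\mathbf k,\mathbf k')$ of total degree $m$. Also $\xi=\sqrt{\nu\ell/p}\cdot\ell^{-1/2}\Xi$, and $\sqrt{\nu\ell/p}\le\epsilon$. Proposition 7 and Lemma 9 therefore give
$$\mathbb P(\mathcal E_t^c)\le2\cdot4^Ke^{-2K}\le2n^{-5\gamma}. \tag{11}$$

Define
$$\widetilde W_t=\sum_{k=1}^KW_t^{(k)},\qquad \widetilde D_t=\sum_{k=0}^{K-1}D_t^{(k)}.$$
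On $\mathcal E_t$ we have $\|\widetilde W_t\|\le2\eta/\sqrt\ell$ and $\|\widetilde D_t\|_\nu\le C_1+1$.

Apply Lemma 8 to $\widetilde W_t$ with $m=K$. The terms of total degree less than $K$ sum to $\widetilde D_t$. For each $k\ge K$ there are at most $2^k$ terms of total degree $k$, and each has norm at most $(C_1\eta)^k$ because $j\le K\le\ell$. The remainder is at most $(2C_1\eta)^{K+1}$. Thus, for small $\epsilon$,
$$\|\Phi_t(\widetilde W_t)-\widetilde D_t\|\le3(2C_1\eta)^K\le n^{-10}. \tag{12}$$
By construction, $\widetilde W_{t+1}=\rho_{t+1}H\widetilde D_t+\sigma N/\tau_{t+1}$. Since $2\|H\|\le n$, we conclude that
$$\|\Psi_t(\widetilde W_t)-\widetilde W_{t+1}\|_F\le n^{-8}. \tag{13}$$

## 5. Stability, and the proofs of Theorems 3 and 4

Let $\mathcal U_t$ be the Frobenius ball of radius $n^{-2}$ about $\widetilde W_t$ in the real symmetric matrices. On $\mathcal E_t$, every $W\in\mathcal U_t$ satisfies
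$$\|W\|\le\frac{3\eta}{\sqrt\ell}\le\min\Big\{\eta,\frac1{2\sqrt{\log n}}\Big\}. \tag{14}$$

For such a $W$, let $Q$ be the spectral projection of $M/\tau_t+W$ onto the eigenvalues outside $[-1,1]$. Define the orthogonal projection
$$\Pi X=QX+(I-Q)XQ .$$

Let $J$ be the derivative of $\Phi_t$ at $W$. By the Daleckii–Krein formula, $J$ acts in an eigenbasis of $M/\tau_t+W$ by multiplying the $(a,b)$ entry by $-(f(x_a)-f(x_b))/(x_a-x_b)$. Here the $x_a$ are the eigenvalues, and the quotient means $f'(x_a)$ when $x_a=x_b$. These multipliers are bounded by $\Gamma$ and vanish when $x_a,x_b\in[-1,1]$. Thus
$$\|J\|\le\Gamma,\qquad J=\Pi J\Pi. \tag{15}$$

**Lemma 10.** On $\mathcal E_t\cap\mathcal E_{t+1}$, the projections $\Pi$ and $\Pi'$ associated with any $W\in\mathcal U_t$ and $W'\in\mathcal U_{t+1}$ satisfy $\|\Pi'H\Pi\|\le C\eta$.

*Proof.* Let $S$ be the inverse of $M/\tau_t+W$ on the range of $Q$, extended by zero. Then $\|S\|\le1$. The matrix $B=MS/\tau_t=Q-WS$ satisfies $B=PB$ and $\|B\|\le2$. Iterating $Q=B+WQS$ gives
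$$Q=\sum_{j\ge0}W^jP\,BS^j .$$
Replacing $W^j$ by $\widetilde W_t^{\,j}$ changes this sum by at most $2n^{-2}\sum_jj\eta^{j-1}\le3n^{-2}$ in norm.

Expand the powers of $\widetilde W_t$ and use $Q=Q^\top$. For $\|X\|_F\le1$ we obtain
$$\Pi X=\sum_{\mathbf k}\big(F_{t,\mathbf k}X_{\mathbf k}+\bar X_{\mathbf k}F_{t,\mathbf k}^\top\big)+R,$$
where $\|X_{\mathbf k}\|_F\le2$, $\|\bar X_{\mathbf k}\|_F\le2$ and $\|R\|_F\le6n^{-2}$. Expand $\Pi'X'$ in the same way for $\|X'\|_F\le1$, and substitute both expansions into $\langle\Pi'X',H\Pi X\rangle$.

The remainders contribute at most $C/n$. Each pair $(\mathbf k,\mathbf k')$ of total degree $m$ contributes four inner products. If $m<K$, each is at most $4\eta^{m+1}$ in absolute value, by (E2) and the fact that $H$ commutes with transposition. If $m\ge K$, each is at most $4n\eta^m$, by (E1) and $\|H\|\le n$. The total is at most
$$\frac Cn+16\sum_{m<K}4^m\eta^{m+1}+16n\sum_{m\ge K}(4\eta)^m\le C\eta. \qquad∎$$

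For $W,\bar W\in\mathcal U_t$ we can write
$$\Psi_t(W)-\Psi_t(\bar W)=\Lambda_t(W-\bar W),$$
where $\Lambda_t$ is $\rho_{t+1}H$ composed with the average of $J$ along the segment from $\bar W$ to $W$. Suppose the events $\mathcal E_t,\dots,\mathcal E_{t+m-1}$ hold. By (15) and Lemma 10, any such operators satisfy
$$\|\Lambda_{t+m-1}\cdots\Lambda_t\|\le(2\Gamma)^m\|H\|(C\eta)^{m-1}\le n2^{-m}\qquad(m\ge1), \tag{16}$$
provided $\epsilon$ is small enough. We now fix $\epsilon$.

**Tracking.** Suppose $\mathcal E_0,\dots,\mathcal E_T$ hold, $W_0=\widetilde W_0$, and $W_{t+1}=\Psi_t(W_t)$. Put $\Delta_t=W_t-\widetilde W_t$. As long as $W_t\in\mathcal U_t$, (13) gives
$$\Delta_{t+1}=\Lambda_t\Delta_t+R_t,\qquad\|R_t\|_F\le n^{-8}.$$
Unrolling this recursion and applying (16) gives $\|\Delta_{t+1}\|_F\le(1+n)n^{-8}\le n^{-6}$. By induction, $W_t\in\mathcal U_t$ for all $t\le T$.

By (12) and (15), $\|\Phi_t(W_t)-\widetilde D_t\|\le\Gamma n^{-6}+n^{-10}\le\nu$. Since $\|\cdot\|_\nu\le\nu^{-1}\|\cdot\|$, this and (14) yield
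$$\|\Phi_t(W_t)\|_\nu\le C_1+2,\qquad\|W_t\|\le\frac1{2\sqrt{\log n}}\qquad(0\le t\le T). \tag{17}$$

*Proof of Theorem 3.* Extend the schedule by $\tau_t=\tau_0$ for $t<0$. Because $\|M\|<\tau_0$, the map $\Phi_{-1}$ is constant and equal to $M/\tau_0$ near zero. Hence $\widetilde D_{-1}=M/\tau_0$, and
$$\widetilde W_0=(HM+\sigma N)/\tau_0=W_0.$$
By (11), the events $\mathcal E_t$ for $0\le t\le n^\gamma$ all hold with probability at least $1-n^{-\gamma}$. The two norm bounds follow from (10) and (17).

For the original rectangular matrices, Weyl's inequality gives $\sigma_{r+1}(\mathcal G(X_{t-1}))<\tau_t$. So $X_t$ has rank at most $r$. ∎

*Proof of Theorem 4.* Take $\tau_t\equiv\tau$. Then $\Phi_t$, $\Psi_t$, $\widetilde W_t$, $\mathcal U_t$ and $\mathcal E_t$ do not depend on $t$, so we drop the index. The single event $\mathcal E$ has probability at least $1-n^{-\gamma}$.

On $\mathcal E$, start from $W_0=\widetilde W$. Tracking holds for all $t$, and (16) gives
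$$\|W_{t+1}-W_t\|_F\le n2^{-t}\|W_1-W_0\|_F .$$
So $W_t$ converges to a fixed point $W_\infty$ of $\Psi$. It lies in the interior of $\mathcal U$ and satisfies (17). It is a dilation, because every value of $\Psi$ is one.

Put $X=M-\tau\Phi(W_\infty)$. Then $\mathcal G(X)=M+\tau W_\infty$ and $X=\tau f(\mathcal G(X)/\tau)$. The norm and rank bounds follow as in the previous proof.

Finally, let $X'$ be a fixed point sufficiently close to $X$. Then $W'=(\mathcal G(X')-M)/\tau$ lies in $\mathcal U$ and is fixed by $\Psi$. Therefore $W'-W_\infty=\Lambda^m(W'-W_\infty)$ for every $m$, with $\Lambda$ as in (16). This forces $W'=W_\infty$, and hence $X'=X$. ∎

## 6. The matching lower bound

For completeness, we check by a standard Bayesian argument that the rate cannot be improved within the incoherent class.

**Proposition 11.** Let $n_1\ge n_2$, let $\sigma>0$, and let $E$ be standard Gaussian. Let $U_0\in\mathbb R^{n_1\times r}$ and $V_0\in\mathbb R^{n_2\times r}$ have orthonormal columns and squared row norms at most $\nu_0$. For every estimator $\widehat M$ there is a rank-$r$ matrix $M$ with $\nu\le2\nu_0$ such that
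$$\mathbb P\Big\{\|\widehat M-M\|_F>\tfrac1{10}\sigma\sqrt{n_1r/p}\Big\}\ge\tfrac13 .$$

*Proof.* Draw $M=(tU_0+G)V_0^\top$, where $G$ has $d=n_1r$ independent $\mathcal N(0,\sigma^2/p)$ entries. Let $v_j^\top$ be the rows of $V_0$. Given the data, the rows of $G$ are independent Gaussians with precision matrices
$$\sigma^{-2}\Big(pI+\sum_j\delta_{ij}v_jv_j^\top\Big).$$
The total trace of these matrices has mean $2dp/\sigma^2$, so it is at most $8dp/\sigma^2$ with probability at least $3/4$. On that event, the arithmetic–geometric mean inequality bounds the posterior density by $(8p/(2\pi\sigma^2))^{d/2}$.

A ball of radius $R$ in $\mathbb R^d$ has volume at most $(2\pi eR^2/d)^{d/2}$. For $R=\sigma\sqrt{d/p}/10$, its posterior mass is therefore at most $(0.08e)^{d/2}<1/2$.

Since $\|\widehat M-M\|_F\ge\|\widehat MV_0-tU_0-G\|_F$, the error exceeds $R$ with probability at least $3/8$. For $t$ large, $M$ has rank $r$ and $\nu\le2\nu_0$ with probability at least $23/24$. As $3/8-1/24=1/3$, some such $M$ has the stated property. ∎
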